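# Local regularity for $\bar\partial$, property (P), and compactness in $\mathbb C^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a smooth bounded pseudoconvex domain in $\mathbb C^n$, the equation $\bar\partial u=f$ has solutions of controlled growth that are smooth wherever $f$ is smooth if and only if the boundary has Catlin's property (P). In particular, local hypoellipticity of the $\bar\partial$-Neumann problem implies (P), and hence compactness. We also construct a smooth bounded pseudoconvex domain in $\mathbb C^2$ whose $\bar\partial$-Neumann operator is compact although (P) fails.

## 1. Introduction

Throughout, $\Omega\subset\mathbb C^n$, $n\ge2$, is a bounded pseudoconvex domain with $C^\infty$ boundary, and $\delta(z)=\operatorname{dist}(z,\mathbb C^n\setminus\Omega)$. We write $\Box$ for the $\bar\partial$-Neumann Laplacian on $(0,1)$-forms, $N=\Box^{-1}$, and $\mathcal L\phi(\xi)=\sum\phi_{z_j\bar z_k}\xi_j\bar\xi_k$. Supports and singular supports are taken in $\overline\Omega$. "Psh" means plurisubharmonic.

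A compact set $X$ has **property (P)** if for every $M$ there is a smooth $\lambda$ near $X$ with $0\le\lambda\le1$ and $\mathcal L\lambda(\xi)\ge M|\xi|^2$. McNeal's property $(\tilde P)$ replaces $0\le\lambda\le1$ by $|\partial\lambda(\xi)|^2\le\mathcal L\lambda(\xi)$, and follows from (P). Either property of $b\Omega$ implies that $N$ is compact [3, 15].

### Previously known results

**Local regularity.** Kohn's local regularity problem asks when $\bar\partial u=f$ has a solution that is smooth wherever $f$ is; see [7].

- Hypoellipticity of $\Box$ is sufficient. It holds in finite type [4], and under superlogarithmic estimates [14]. It also holds under additional hypotheses on subelliptic multipliers, as in Khanh–Zampieri [13] and Baracco–Pinton–Zampieri [1].
- If no growth restriction is imposed, so that one works in $L^2_{\rm loc}(\Omega)$, the necessary and sufficient condition is that no compact subset of $b\Omega$ picks up psh hull. This is due to Catlin, Diederich–Pflug and Sibony [2, 9, 18]; see [21]. In $\mathbb C^2$ it says that $b\Omega$ contains no analytic disc, which is strictly weaker than (P) [17].

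To my knowledge, no characterization was known for solutions in $L^2$ or of a fixed order of growth.

**Compactness versus (P).** The two are equivalent on convex domains [11, 12], and on smooth complete Hartogs domains in $\mathbb C^2$ (Christ–Fu [6]). Wang, Yuan and Zhang [22] recently found a domain in $\mathbb C^3$ with compact $N$ and an analytic disc in the boundary, so that (P) fails. In $\mathbb C^2$ a disc prevents compactness [12, Proposition 9], and the question remained open there.

### New results

**Theorem A.** *The following are equivalent.*

*(a) $b\Omega$ has property (P).*

*(b) For $1\le q\le n$, every $\bar\partial$-closed $f\in L^2_{0,q}(\Omega)$ has a solution $u$ of $\bar\partial u=f$ such that $\delta^\varepsilon u\in L^2$ for all $\varepsilon>0$, and, for all $p\in\overline\Omega$ and $0\le s'<s$,*
$$f\in H^s\text{ near }p\quad\Longrightarrow\quad u\in H^{s'}\text{ near }p.$$
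*In particular, $\operatorname{sing\,supp}u=\operatorname{sing\,supp}f$.*

*(c) Every $\bar\partial$-closed $(0,1)$-form in $\bigcup_{s>0}H^s(\Omega)$ has an $L^2$ solution with the same singular support.*

*(d) There are integers $k,m\ge0$ such that every $\bar\partial$-closed $f\in C^k_{0,1}(\overline\Omega)$ has a solution with $\delta^mu\in L^2$ and $\operatorname{sing\,supp}u\subset\operatorname{supp}f$.*

One cannot take $\varepsilon=0$ in (b), even on convex domains (Section 4).

Call $\Box$ *hypoelliptic in* an open set $U\subset\mathbb C^n$ if $U\cap\operatorname{sing\,supp}Nf\subset\operatorname{sing\,supp}f$ for all $f\in L^2_{0,1}(\Omega)$.

**Corollary B.**

*(i) If $\Box$ is hypoelliptic in $U$, then every compact subset of $U\cap b\Omega$ has (P). Hence local compactness estimates hold in $U$.*

*(ii) If $\Box$ is hypoelliptic everywhere, it loses no derivatives: for $s\ge0$ and cutoffs with $\chi'=1$ near $\operatorname{supp}\chi$,*
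$$\|\chi Nf\|_s\le C(\|\chi'f\|_s+\|f\|_0).$$

*(iii) If the Bergman kernel $K_\Omega(z,w)$ is bounded on $\{|z-w|\ge\eta\}$ for every $\eta>0$, then $b\Omega$ has (P).*

Thus the compactness hypothesis of [13, Theorem 1.1] is necessary for hypoellipticity near the point in question. The solution in Theorem A is not the canonical one, and I do not claim the converse of (i); compare [5].

**Theorem C.** *There is a smooth bounded pseudoconvex domain in $\mathbb C^2$ on which $N$ is compact, but whose boundary has neither (P) nor $(\tilde P)$.*

Altogether,
$$\Box\text{ hypoelliptic}\ \Longrightarrow\ \text{local regularity as in (c)}\ \Longleftrightarrow\ (P)\ \Longrightarrow\ N\text{ compact},$$
and the last arrow cannot be reversed even in $\mathbb C^2$.

Sections 5 and 6, which prove Theorem C, are independent of Sections 2–4. Standard facts of the $L^2$ theory are in [20].

## 2. Local regularity implies (P)

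A *Jensen measure* for $p\in X$ is a probability measure $\mu$ on $X$ with $\phi(p)\le\int\phi\,d\mu$ for all continuous psh $\phi$ near $X$. We use two results of Sibony [17]; see also [12, Propositions 7 and 8].

- A compact set has (P) if and only if, for each of its points, the only Jensen measure is the point mass.
- A finite union of compact sets with (P) has (P).

The next lemma is analogous to Bishop's peak point criterion. Its exponent $d$ must be independent of $V$.

**Lemma 2.1.** *Let $X$ be compact. Suppose that for each $p\in X$ there is $d>0$ with the following property. For every open $V\ni p$ there are functions $H_t$, each holomorphic near $X$, such that as $t\to0^+$,*
$$|H_t(p)|\gtrsim t^{-1/2},\qquad \sup_X|H_t|\lesssim t^{-d},\qquad \sup_{X\setminus V}|H_t|\lesssim1.$$
*Then $X$ has (P).*

*Proof.* Let $\mu$ be a Jensen measure for $p$. Apply its defining inequality to $\log^+|H_t|/\log(1/t)$ and let $t\to0$. This gives $\mu(V)\ge1/(2d)$ for every $V$, so $\mu(\{p\})>0$.

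If $\mu$ were not the point mass, removing its atom at $p$ and renormalizing would give a Jensen measure for $p$ with no atom at $p$. We have just shown that this is impossible. ∎

**Proposition 2.2.** *Suppose (d) holds with its last requirement weakened to $U\cap\operatorname{sing\,supp}u\subset\operatorname{supp}f$, where $U$ is open. Then every compact subset of $U\cap b\Omega$ has (P).*

*Proof.* As in [2, 9], we cut off a singular holomorphic function.

Let $B$ be a small ball centered on $b\Omega$ with $\overline{2B}\subset U$. Let $\nu$ be the outer unit normal at its center, and put $X=\overline B\cap b\Omega$. It suffices to prove that $X$ has (P). For some $t_0>0$ and all $0\le t\le t_0$,
$$\delta(z-t\nu)\ge ct\quad(z\in\overline\Omega\cap2B),\qquad p+t\nu\notin\Omega\quad(p\in X).$$

Fix $p\in X$. The function $p+\lambda\nu\mapsto(1-t_0/\lambda)^{1/2}$ is holomorphic and square integrable on $\Omega\cap(p+\mathbb C\nu)$. By the Ohsawa–Takegoshi theorem [16], it extends to a holomorphic $G\in L^2(\Omega)$. Thus
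$$|G(p-t\nu)|\gtrsim t^{-1/2},\qquad|\partial^\gamma G|\lesssim\delta^{-n-|\gamma|}.$$
Put $l=n+k+1$ and
$$g(z)=\frac1{(l-1)!}\int_0^{t_0}s^{l-1}G(z-s\nu)\,ds.$$
This function is holomorphic on $\Omega\cap2B$ and $C^k$ on $\overline\Omega\cap2B$. By Taylor's formula at $z-t_0\nu$, the difference $\partial_\nu^lg-G$ is bounded.

Given $V$, take $\chi\in C_c^\infty(V\cap2B)$ equal to $1$ near $p$. Let $u$ be the solution provided by the hypothesis for $f=g\,\bar\partial\chi$. It is smooth up to the boundary near $p$ and near $X\setminus V$. The function $h=\chi g-u$ is holomorphic on $\Omega$, and $\delta^mh\in L^2$. Hence
$$H_t(z)=(\partial_\nu^lh)(z-t\nu)$$
satisfies the hypotheses of Lemma 2.1 with $d=m+n+l$. ∎

This proves (d)⇒(a). The implications (b)⇒(c)⇒(d) are immediate.

*Proof of Corollary B.* For (i), apply Proposition 2.2 with $u=\bar\partial^*Nf$. The compactness estimates follow from [3].

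For (ii), $N$ is compact by (i), hence bounded on every $H^s$ by the Kohn–Nirenberg theorem [12, Theorem 3]. This bounds $\chi N\chi'f$. The operator $\chi N(1-\chi')$ maps $L^2$ into $C^\infty(\overline\Omega)$, and is continuous by the closed graph theorem.

For (iii), take $X$ and $\nu$ as above and $H_t(z)=K_\Omega(z-t\nu,p-t\nu)$. Then $|H_t|\lesssim t^{-2n}$ on $X$, and $H_t(p)\gtrsim|G(p-t\nu)|^2\gtrsim t^{-1}$. The third condition of Lemma 2.1 is the hypothesis. ∎

## 3. Property (P) implies local regularity

Assume (a). We split $f$ into pieces defined on shrinking neighborhoods of $\overline\Omega$, solve for each piece, and sum. Such summation is familiar from Dufresnoy's work on Whitney forms. Here we add weights that record the Sobolev regularity of $f$ at each point.

### 3.1. Neighborhoods and weights

The following facts essentially go back to [17].

**Lemma 3.1.**

*(i) There is a smooth defining function $\rho$ such that $\Omega_t=\{\rho<t\}$ is pseudoconvex for all small $t>0$.*

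*(ii) For real $a\in C(\overline\Omega)$ and $\varepsilon>0$, there is a smooth psh $\psi$ near $\overline\Omega$ with $-\psi>a$ on $\overline\Omega$ and $-\psi<a+\varepsilon$ on $b\Omega$.*

*Proof.* Let $\lambda$ be as in (P), with $M$ large.

(i) Near $b\Omega$, a fixed defining function $r$ satisfies
$$\mathcal Lr(\xi)\ge-C|r||\xi|^2-C|\xi||\partial r(\xi)|.$$
Set $\mu=e^\lambda/6$ and $\rho=re^\mu$ near $b\Omega$. Where $r>0$ and $\partial\rho(\xi)=0$, we have $\partial r(\xi)=-r\,\partial\mu(\xi)$. Since $1/6\le\mu\le1/2$,
$$\rho^{-1}\mathcal L\rho(\xi)\ge\mathcal L\mu(\xi)-2|\partial\mu(\xi)|^2-C'|\xi|^2\ge(M/6-C')|\xi|^2.$$

(ii) Choose a smooth $\chi$ with $a+\varepsilon/2<-\chi<a+\varepsilon$ on $\overline\Omega$. For large $M$, the function $\chi+\varepsilon\lambda/4$ is psh near $b\Omega$. By [8] there is $\varrho\in C(\overline\Omega)$, negative and psh in $\Omega$ and zero on $b\Omega$. For large $A$,
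$$\max\{\chi+\varepsilon\lambda/4+A\varrho,\ \min\nolimits_{\overline\Omega}\chi\}$$
extends by a constant from a boundary collar to a psh function continuous on $\overline\Omega$. It satisfies both inequalities. By [10], any such function is a uniform limit of smooth psh functions defined near $\overline\Omega$. ∎

### 3.2. Solving at one scale

Fix a lower semicontinuous $\sigma:\overline\Omega\to[0,\infty]$ with $\sigma=\infty$ on $\Omega$. Let $t$ run through $t_0,t_0/2,t_0/4,\dots$, with $t_0$ small.

Consider a family of smooth forms $g_t$ on $\overline{\Omega_{ct}}$, for a fixed $c\in(0,1]$. Call it **admissible** if, for every $p\in\overline\Omega$ and every real $s<\sigma(p)$, there is a neighborhood $V$ of $p$ such that
$$\big\|(1+\delta/t)\,t^{|\gamma|}\partial^\gamma g_t\big\|_{L^2(V\cap\Omega_{ct})}=O(t^s)\quad\text{for every }\gamma.\tag{1}$$

Below, $\vartheta$ is the formal adjoint of $\bar\partial$. The operator $\Delta=\bar\partial\vartheta+\vartheta\bar\partial$ acts on coefficients as a multiple of the Laplacian.

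**Lemma 3.2.** *If $(g_t)$ is an admissible family of $\bar\partial$-closed $(0,q)$-forms, $q\ge1$, then $g_t=\bar\partial u_t$ for an admissible family $(u_t)$, with $c$ replaced by $c/2$.*

*Proof.* The continuous functions
$$a_k(z)=\min\Big\{k,\ \inf_{y\in\overline\Omega}\big(\sigma(y)+k|z-y|\big)\Big\}-\frac1k$$
increase with $k$ on $\mathbb C^n$. On $\overline\Omega$ they converge to $\sigma$, and $a_k+1/k\le\sigma$. Since $\sigma=\infty$ on $\Omega$, Lemma 3.1 gives smooth psh functions $\psi_k$ near $\overline\Omega$ with
$$a_k<-\psi_k<\sigma\quad\text{on }\overline\Omega.$$

For each fixed $k$, (1) and a finite covering of $\overline\Omega$ give
$$\|t^{\psi_k}(1+\delta/t)g_t\|_{L^2(\Omega_{ct})}\to0\qquad(t\to0).$$
Choose $k(t)\to\infty$ so slowly that, for $k=k(t)$, this norm is at most $1$, and $\psi_k$ is psh with $-\psi_k>a_k$ on $\Omega_{ct}$. For the finitely many initial values of $t$ where this is impossible, use $\psi=0$.

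On $\Omega_{ct}$, the function $d_t=\operatorname{dist}(\cdot,b\Omega_{2ct})$ is comparable to $t+\delta$, and $-\log d_t$ is psh. Apply Hörmander's theorem with the psh weight
$$2\log(1/t)\,\psi_{k(t)}-2\log(d_t/t).$$
It gives $w_t$ with $\bar\partial w_t=g_t$ and
$$\|t^{-a_{k(t)}}(1+\delta/t)w_t\|_{L^2(\Omega_{ct})}\le C.$$
If $s<\sigma(p)$, then $a_k>s$ on a fixed neighborhood of $p$ for all large $k$. So $(w_t)$ satisfies (1) for $\gamma=0$.

To control derivatives, let $\eta_t$ be a standard radial mollifier of radius $c't$, with $c'$ small. Let $E$ be the radial fundamental solution of $\Delta$. By the mean value property, $e_t=E-\eta_t*E$ is supported in the same ball as $\eta_t$. Also $\|\nabla e_t\|_{L^1}\lesssim t$. Put
$$u_t=\eta_t*w_t+\vartheta(e_t*g_t)=w_t-\bar\partial\vartheta(e_t*w_t).$$
The second expression shows that $\bar\partial u_t=g_t$. The first gives (1) for all $\gamma$. ∎

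### 3.3. Proof of (a)⇒(b)

**Step 1: reduction to harmonic coefficients.** Solve $\Delta w=f$ with coefficients in $H^1_0(\Omega)$. By local regularity for the Dirichlet problem, $\vartheta w$ is $H^{s+1}$ near each point of $\overline\Omega$ near which $f$ is $H^s$. The form $f-\bar\partial\vartheta w=\vartheta\bar\partial w$ is annihilated by both $\bar\partial$ and $\vartheta$. We may therefore assume that $f$ has harmonic coefficients. Take
$$\sigma(p)=\sup\{s\ge0:f\in H^s\text{ near }p\}.$$

We use a standard consequence of interior estimates on Whitney balls. If a harmonic $f$ is $H^s$ near $p$, with $s\ge0$, then
$$\delta^{k-s}\nabla^kf\in L^2\text{ near }p\quad\text{for all integers }k>s,\tag{2}$$
on a neighborhood independent of $k$.

**Step 2: extension to $\Omega_t$.** Cover $b\Omega$ by finitely many small balls $B_\alpha$, with constant real vectors $\nu_\alpha$ satisfying $d\rho(\nu_\alpha)\ge2$ on $2B_\alpha$. Add an open set $B_0\Subset\Omega$, with $\nu_0=0$, to cover $\overline\Omega$. Let $(\chi_\alpha)$ be a subordinate partition of unity near $\overline\Omega$.

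Take a continuous, rapidly decreasing $\kappa$ on $[1,\infty)$ with $\int\kappa=1$ and $\int\lambda^j\kappa=0$ for $j\ge1$ [19, Chapter VI, §3.2]. Define
$$f_t^\alpha(z)=\int_1^{t^{-1/2}}f(z-t\lambda\nu_\alpha)\kappa(\lambda)\,d\lambda,\qquad F_t=\sum_\alpha\chi_\alpha f^\alpha_t.$$
Then $F_t$ is smooth on $\overline{\Omega_t}$, and $F_t\to f$ locally uniformly in $\Omega$.

We claim that $f^\alpha_t-f^\beta_{t'}$ satisfies (1) on $B_\alpha\cap B_\beta$, for $t'\in\{t,2t\}$. It suffices to prove the bound when $s\ge0$ and $f\in H^s$ near $p$.

Every convex combination $y$ of the points occurring in the two integrals satisfies
$$|y-z|\lesssim\sqrt t,\qquad\delta(y)\gtrsim t+\delta(z).$$
Expand $\partial^\gamma f$ at $z-t\nu_\alpha$ to order $k-1$, where $k\ge s+1$. The Taylor coefficients are bounded by a power of $1/t$. By the moment conditions, both integrals therefore reproduce the value of the Taylor polynomial at $z$, up to $O(t^\infty)$.

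In the integral remainders, $y$ is a translate of $z$. By Minkowski's inequality, their contribution to (1) is at most
$$C\,t^{k+|\gamma|-1}\big\|\delta\,\nabla^{k+|\gamma|}f\big\|_{L^2(V'\cap\{\delta\ge c't\})},$$
where $V'$ is slightly larger than $V$. This is $O(t^s)$ by (2), which proves the claim.

It follows that $F_t-F_{2t}$ is admissible, and so is
$$\bar\partial F_t=\sum_{\alpha,\beta}\chi_\beta\,\bar\partial\chi_\alpha\wedge(f_t^\alpha-f_t^\beta).$$

**Step 3: summation.** Lemma 3.2 gives an admissible $(v_t)$ with $\bar\partial v_t=\bar\partial F_t$. If $q=n$, take $v_t=0$. Set
$$g_{t_0}=F_{t_0}-v_{t_0},\qquad g_t=(F_t-v_t)-(F_{2t}-v_{2t})\quad(t<t_0).$$
This family is closed and admissible, and $\sum g_t=f$ in $\Omega$. Apply Lemma 3.2 again to write $g_t=\bar\partial u_t$, and put $u=\sum u_t$. The series converges in $C^\infty(\Omega)$, so $\bar\partial u=f$.

For $0<\varepsilon\le1$ we have $\delta^\varepsilon\le t^\varepsilon(1+\delta/t)$. Since $\sigma\ge0$, (1) gives $\|\delta^\varepsilon u_t\|_{L^2(\Omega)}=O(t^{\varepsilon/2})$. Hence $\delta^\varepsilon u\in L^2$.

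If $0\le s'<s''<\sigma(p)$, then (1) and interpolation give $\|u_t\|_{H^{s'}}=O(t^{s''-s'})$ on a neighborhood of $p$ in $\overline\Omega$. Thus $u$ is $H^{s'}$ near $p$. This completes the proof of Theorem A. ∎

## 4. The loss in Theorem A is necessary

**Proposition 4.1.** *There are a smooth bounded convex domain in $\mathbb C^2$ with (P), and a $\bar\partial$-closed $f\in L^2_{0,1}$, such that no $L^2$ solution has the same singular support as $f$.*

*Proof.* Write $z=x+iy$ and let
$$\Omega=\{P(x)+\Theta(y)+|w-1|^2<1\}.$$
Here $P,\Theta\ge0$ are smooth, even, convex and unbounded. We require that $\Theta=0$ on $[-1,1]$, that $P''>0$ off $0$, and that $P(x)=\exp(-\exp(x^{-2}))$ near $0$.

An analytic disc in $b\Omega$ must lie in $\{x=0\}$, and is therefore constant. A bounded convex domain without boundary discs has (P) [11].

Suppose every closed $L^2$ form had a solution as in the statement. Let $\chi=1$ near $0$, with support in the ball of radius $1/4$. Fix a small neighborhood $W$ of the three points $0$ and $(\pm i/2,0)$. By the open mapping theorem, for every holomorphic $g\in L^2(\Omega)$ we can solve $\bar\partial u=g\bar\partial\chi$ with
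$$\|u\|_{L^2}+\|u\|_{L^\infty(W\cap\Omega)}\le C\|g\|_{L^2}.$$

For small $a>0$, put $t=4P(2a)$ and $g=t/(w+t)^2$. The holomorphic functions $h=\chi g-u$ are bounded in $L^2$, uniformly in $a$. Consider $h(\cdot,t)$ on the rectangle $|x|\le a$, $|y|\le1/2$.

The mean value inequality on polydiscs of radii $(a,t/2)$ gives $|h|\le C/(at)$ there. On the short sides $|h|\le C$, while $|h(0,t)|\ge1/(8t)$. The short sides have harmonic measure at least $1/\cosh(\pi/(4a))\ge e^{-1/a}$ at the center. The two-constants theorem gives
$$e^{-1/a}\log(1/t)\le\log(C/a).$$
This fails as $a\to0$, because $\log(1/t)=e^{1/(4a^2)}-\log4$. ∎

## 5. A spectral gap with few generators

The domain of Theorem C will be a bundle of discs. Its Levi form vanishes over a square from which many small holes have been removed, as in the Hartogs examples of Sibony, Matheos and Christ–Fu (see [6, 12]). As in [6], compactness is to come from the holonomy around the holes.

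For rotations, covering frequencies up to $e^{CL}$ takes on the order of $L$ holes. Smoothness then makes their capacity too large; this is the mechanism behind the equivalence in [6]. We show that $O(\sqrt L)$ noncommuting Möbius maps suffice. The idea is suggested by the restricted spectral gaps of Bourgain–Yehudayoff and Boutonnet–Ioana–Salehi Golsefidy, but we do not use their results.

### 5.1. Notation

The group $SU(1,1)$ acts on the unit disc $\mathbb D$. An element
$$X=\begin{pmatrix}i\alpha&\beta\\\bar\beta&-i\alpha\end{pmatrix}$$
of its Lie algebra $\mathfrak g$ generates the real vector field
$$V_X=\xi_X\partial_\zeta+\overline{\xi_X}\,\partial_{\bar\zeta},\qquad\xi_X=\beta+2i\alpha\zeta-\bar\beta\zeta^2.$$
On the unit circle, $V_X=2(\alpha+\operatorname{Im}(\beta\bar\zeta))\partial_\theta$. Call $X$ **positive** if $\alpha>|\beta|$. The positive elements form an open convex cone, invariant under conjugation. Fix a positive $X_0$.

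The operators $\pi(g)v=(v\circ g)\,g'$ are unitary on $L^2(\mathbb D)$, and $\pi(gh)=\pi(h)\pi(g)$. They commute with the orthogonal projection $\Pi$ onto the Bergman space $\mathcal H$. The generator of $\pi(e^{tX})$ is $D_X=V_X+\xi_X'$.

Let $e_j=\sqrt{j/\pi}\,\zeta^{j-1}$, $j\ge1$, be the usual orthonormal basis of $\mathcal H$. Put
$$\Lambda e_j=je_j,\qquad\|v\|_{\pm1}=\|\Lambda^{\pm1}v\|,\qquad\mathcal H^\infty=\mathcal H\cap C^\infty(\overline{\mathbb D}).$$
In this basis $D_X$ is tridiagonal, with entries $O(j|X|)$. Thus $\|D_Xv\|\le C|X|\|v\|_1$.

Since $\|v\|_1\asymp\|v\|+\|v'\|$, the operators $\pi(g)$ are uniformly bounded for $\|\cdot\|_1$ when $g$ stays in a compact set. By duality the same holds for $\|\cdot\|_{-1}$.

### 5.2. The gap

Put $b=2^{15}$.

**Lemma 5.1.** *For every sufficiently large perfect square $L$, there are $m=2^{13}\sqrt L$ positive elements $X_1,\dots,X_m$ with $|X_i|\le Ce^{-L}$ such that, for $v\in\mathcal H^\infty$,*
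$$\|v\|^2\le C\Big(\frac1m\sum_{i=1}^m\|\pi(e^{X_i})v-v\|^2+e^{6L}\|v\|_{-1}^2+e^{-2bL}\|v\|_1^2\Big).\tag{3}$$
*The constant $C$ is absolute.*

*Proof.* Write $\varepsilon=e^{-L}$ and $M=2^{10}\sqrt L$.

**Step 1: an exponential sum.** Let $x_i=3^{-i}\varepsilon$ for $1\le i\le M$. We find $y_1,\dots,y_M\in[1,1+\varepsilon]$ such that
$$\frac1{M^2}\sum_{i,j}|e^{\sqrt{-1}\,\tau x_iy_j}-1|^2\ge\frac15\qquad(\varepsilon^{-3}\le\tau\le\varepsilon^{-b}).\tag{4}$$

The Riesz product $\prod_i(1+\frac12\cos\eta x_i)$ has mean $1$ over its period $2\pi3^M/\varepsilon$, which is at most $\varepsilon^{-2}$. Since $\log(1+u/2)\ge u/2-1/4$ for $|u|\le1$, the product is at least $e^{M/8}$ on
$$\mathcal B=\Big\{\eta:\frac1M\sum_i\cos\eta x_i>\frac34\Big\}.$$
Hence $\mathcal B$ has relative measure at most $2e^{-M/8}$ in every interval of length at least $\varepsilon^{-2}$.

Choose the $y_j$ independently and uniformly. For fixed $\tau\ge\varepsilon^{-3}$, the probability that $\tau y_j\in\mathcal B$ for at least half of the indices is at most
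$$2^M(2e^{-M/8})^{M/2}=e^{-2bL+O(\sqrt L)}.$$
There are at most $e^{bL}$ integers in the range in (4). Some choice of the $y_j$ therefore gives
$$M^{-2}\sum_{i,j}\cos(\tau x_iy_j)\le7/8$$
at all of these integers. The left side is $\varepsilon$-Lipschitz in $\tau$, so it is at most $9/10$ on the whole range. This proves (4).

**Step 2: two affine groups.** Transfer $\mathcal H$ unitarily to the upper half-plane by the Cayley map. Let
$$T_x\zeta=\zeta+x,\qquad S_y\zeta=y\zeta,\qquad J\zeta=-1/\zeta.$$
Let $\mathcal G$ be the list of the $4M$ maps $T_{x_i}$, $S_{y_j}$, $JT_{x_i}J$, $JS_{y_j}J$. Each is within $O(\varepsilon)$ of the identity. Put
$$d(g)=\|\pi(g)v-v\|,\qquad\mathcal D^2=\frac1M\sum_{g\in\mathcal G}d(g)^2.$$
The function $d$ is subadditive, and $d(g^{-1})=d(g)$. Since $T_{xy}=S_yT_xS_y^{-1}$,
$$M^{-2}\sum_{i,j}d(T_{x_iy_j})^2\le C\mathcal D^2.\tag{5}$$

By the Paley–Wiener theorem, $\mathcal H$ is $L^2((0,\infty),d\tau/\tau)$, and $\pi(T_x)$ is multiplication by $e^{ix\tau}$. The contraction $C_sv=v(\cdot+is)$ is multiplication by $e^{-s\tau}$. Take $s=\varepsilon^3/4$, and split the frequencies into three ranges.

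- For $\tau\le\varepsilon^{-3}$, we have $1-e^{-s\tau}\le1/4$.
- The part of $v$ with $\varepsilon^{-3}\le\tau\le\varepsilon^{-b}$ has norm at most $C\mathcal D$, by (4) and (5).
- The part with $\tau\ge\varepsilon^{-b}$ has norm at most $C\varepsilon^b\|v\|_1$, because multiplication by $i\tau$ is one of the operators $D_X$.

Therefore
$$\|v-C_sv\|\le\tfrac14\|v\|+C\mathcal D+C\varepsilon^b\|v\|_1.$$
Applying this to $\pi(J)v$ gives the same bound for the contraction $C_s'=\pi(J)C_s\pi(J)$. Consequently
$$\tfrac12\|v\|\le\|C'_sC_sv\|+C\mathcal D+C\varepsilon^b\|v\|_1.\tag{6}$$

The operator $C_s'C_s$ is the pullback of $v\,d\zeta$ by a Möbius map. The image of that map is the disc with diameter $[is,\,is+i/s]$. In the disc model, this image lies in $\{|\zeta|\le1-s\}$. Writing $v=\sum v_je_j$, we get
$$\|C'_sC_sv\|^2\le\sum_j(1-s)^{2j}|v_j|^2\le s^{-2}\|v\|_{-1}^2.\tag{7}$$

**Step 3: positivity.** Let $R=\exp(A\varepsilon X_0)$, with $A$ a large absolute constant. For $g=e^Y\in\mathcal G$ with $|Y|\le C\varepsilon$,
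$$\log(Rg)=A\varepsilon X_0+Y+O_A(\varepsilon^2)$$
is positive. Let the $X_i$ consist of these $4M$ logarithms and $4M$ copies of $A\varepsilon X_0$. Since $d(g)\le d(R)+d(Rg)$, inequalities (6) and (7) give (3). ∎

## 6. Proof of Theorem C

### 6.1. The connection

Write $z=x+iy$ and $Q_0=[0,1]^2$. For $k\ge k_0$, with $k_0$ large, put
$$\ell_k=4^{-k},\qquad L_k=2^{12k},\qquad m_k=2^{6k+13},\qquad r_k=4^{-2^{11k}}.$$
We define inductively open squares of side $r_k$, the **holes** of generation $k$. We also define smooth maps $F_k:\mathbb C\to\mathfrak g$, positive on these holes and zero elsewhere. Set
$$a_k(x,y)=\int_0^yF_k(x,t)\,dt,\qquad a_{<k}=\sum_{k_0\le j<k}a_j.$$

Fix $k$, and drop it from $\ell_k$, $m_k$, $r_k$.

**Cells and holes.** Divide $Q_0$ into squares $Q=[x_0,x_0+\ell]\times[y_0,y_0+\ell]$. In each column, divide $[x_0+\ell/8,x_0+\ell/4]$ into $1/\ell$ equal intervals. Assign a different one, $I_Q$, to each square of the column.

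Call $Q$ **live** if it is not contained in the closure of an earlier hole. For live $Q$, put
$$R_Q=I_Q\times[y_0+\ell/4,\ y_0+\ell].$$
Divide $I_Q$ into $m$ equal intervals $I_i$ with midpoints $x_i$. The holes in $Q$ are
$$(x_i,x_i+r)\times(y_0+\ell/2,\ y_0+\ell/2+r),\qquad1\le i\le m.$$

Every hole is a $4$-adic square, and its lower edge lies on a grid line of each later generation. An earlier hole that meets a live $Q$ therefore lies in the bottom quarter of $Q$. Thus $a_{<k}=a_{<k}(x)$ is independent of $y$ on $R_Q$.

**Curvature.** Let $g:I_Q\to SU(1,1)$ solve $dg/dx=a_{<k}(x)g$, with $g=I$ at the left endpoint. Fix a smooth function $\omega$ of integral $1$, positive on $(0,1)$ and zero elsewhere. Put $\omega_r(t)=r^{-1}\omega(t/r)$. With the $X_i$ of Lemma 5.1 for $L=L_k$, define on $Q$
$$F_k=\sum_{i=1}^m\omega_r(x-x_i)\,\omega_r(y-y_0-\ell/2)\;g(x)X_ig(x)^{-1}.$$

**Convergence.** If $|a_{<k}|\le1$, then $g$ stays in a fixed compact set. For large $k_0$ it follows that
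$$|F_k|,\ |a_k|\le Cr_k^{-2}e^{-L_k}\le e^{-L_k/2}.\tag{8}$$
So $|a_{<k}|\le1$ and (8) hold for all $k$, by induction. For $j\ge1$, the equation for $g$ gives
$$\|F_k\|_{C^j}\le C_j\,r_k^{-j-2}e^{-L_k}\big(1+\|a_{<k}\|_{C^{j-1}}\big)^j.$$
Since $\sum_kr_k^{-j-2}e^{-L_k}<\infty$, induction on $j$ shows that $\sum F_k$ and $\sum a_k$ converge in $C^\infty$.

Finally let $F_0=\omega_0X_0$, where $\omega_0\ge0$ is a small smooth function on $\mathbb C$ that vanishes exactly on $Q_0$. Put
$$F=F_0+\sum_{k\ge k_0}F_k,\qquad a(x,y)=\int_0^yF(x,t)\,dt,\qquad K=Q_0\setminus\bigcup\text{holes}.$$
Then $F=\partial_ya$ vanishes on the compact set $K$ and is positive elsewhere. We can make $\sup_{|z|\le5}|a|$ as small as we wish.

### 6.2. The domain

Solve
$$\partial_{\bar z}\Gamma+\tfrac12\Gamma a=0\quad\text{on }\{|z|<5\}$$
by a Neumann series for the Cauchy transform. This gives a smooth matrix function $\Gamma$ uniformly close to $I$. Letting matrices act as Möbius maps, define
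$$\Phi(z,\zeta)=(z,w)=(z,\Gamma(z)\zeta).$$
This embeds $\{|z|<5,\ |\zeta|<2\}$ in $\mathbb C^2$. In the coordinates $(z,\zeta)$, put
$$\mathcal X=\partial_x+V_{a(z)},\qquad\mathcal Y=\partial_y,\qquad Z=\tfrac12(\mathcal X-i\mathcal Y).$$
The equation for $\Gamma$ says that $\bar Zw=0$, and clearly $\bar Zz=0$. Thus $Z$ and $\partial_\zeta$ span $T^{1,0}\mathbb C^2$.

Let $\rho=|\zeta|^2-1$. The field $Z$ is tangent to $\{\rho=0\}$, and $[Z,\bar Z]=-\frac i2V_F$. If $\alpha,\beta$ are the entries of $F(z)$, the Levi form of this hypersurface is
$$\mathcal L\rho(Z)=\partial\rho([Z,\bar Z])=\alpha+\operatorname{Im}(\beta\bar\zeta).$$
It vanishes over $K$ and is positive elsewhere.

To close up the hypersurface, take
$$\rho_1=e^{A\rho}-1,\qquad\rho_2=|z|^2+\eta|w|^2-9.$$
For small $\eta>0$, their zero sets meet transversally near $|z|=3$. For large $A$, both functions are strictly psh near this intersection. Round the corner of $\{\rho_1<0,\rho_2<0\}$ with a regularized maximum.

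We obtain a smooth bounded pseudoconvex domain $\Omega$ that agrees with $\{|\zeta|<1\}$ over $|z|\le2$. Its set of weakly pseudoconvex points is exactly $\Phi(K\times b\mathbb D)$.

### 6.3. Properties (P) and $(\tilde P)$ fail

Suppose $(\tilde P)$ holds, and let $\lambda$ correspond to $M$. Over $K$ we have $[Z,\bar Z]=0$, so
$$4\mathcal L\lambda(Z)=(\mathcal X^2+\mathcal Y^2)\lambda.$$
Also $|Z|\ge1$. By continuity there is a neighborhood $W$ of $K$ such that
$$(\mathcal X^2+\mathcal Y^2)\lambda\ge M+\tfrac12\big(|\mathcal X\lambda|^2+|\mathcal Y\lambda|^2\big)\quad\text{on }W\times b\mathbb D.$$
Multiply by $h(z)^2$, where $h$ is real, Lipschitz and compactly supported in $W$. Integration by parts with respect to $dx\,dy\,d\theta$ and the Cauchy–Schwarz inequality give
$$M\int h^2\le C\int(|\nabla h|^2+h^2),\tag{9}$$
with $C$ independent of $M$, $W$ and $h$.

For a hole $H$ of generation $k$, let $\psi_H$ be the logarithmic cutoff equal to $1$ within distance $r_k$ of its center and to $0$ beyond distance $\sqrt{r_k}$. There are at most $16^km_k=2^{10k+13}$ such holes. Hence
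$$\sum_H\int|\nabla\psi_H|^2\le C\sum_{k\ge k_0}\frac{2^{10k}}{\log(1/r_k)}\le C\sum_{k\ge k_0}2^{-k}.$$
For large $k_0$, the supports of all the $\psi_H$ have total area less than $1/4$.

Fix $h_0\in C_c^\infty((0,1)^2)$ equal to $1$ on a set of area $1/2$. Finitely many holes cover the compact set $Q_0\setminus W$. Taking the maximum over these holes, put
$$h=h_0\,(1-\max\psi_H).$$
Then $\operatorname{supp}h\subset W$ and $\int h^2\ge1/4$, while $\|h\|_{H^1}$ is bounded independently of $W$. This contradicts (9) for large $M$. So $(\tilde P)$ fails, and therefore (P) fails.

### 6.4. The main estimate

For a smooth function $v(z,\zeta)$, let $\|v\|$ denote its norm in $L^2(\mathbb D)$, which is a function of $z$. For $S\subset\mathbb C$, set
$$E(v;S)=\int_S\big(\|(\partial_x+D_a)v\|^2+\|\partial_yv\|^2\big)\,dx\,dy.$$
Since $D_a$ is skew-symmetric,
$$\int_S\big|\nabla\|v\|\big|^2\le E(v;S).\tag{10}$$

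**Lemma 6.1.** *Let $Q$ be a live square of generation $k$, with $k$ large. Suppose $v$ is smooth, with values in the span of the $e_j$ for which $4L_k\le\log j\le5L_{k+1}$. Then*
$$\int_Q\|v\|^2\le C\ell_k\,E(v;Q),$$
*with $C$ independent of $k$ and $Q$.*

*Proof.* Write $R=R_Q$. The $x$-projections of the other holes of generation $k$ miss $I_Q$. So do those of generation $k+1$, since they lie in $\ell(\frac14\mathbb Z+[\frac1{32},\frac1{16}])$. By (8), on $R$ we have
$$a=a_{<k}+g\tilde ag^{-1}+O(e^{-L_{k+2}/2}),$$
where $\tilde a=g^{-1}a_kg$ satisfies
$$\tilde a=0\quad(y\le y_0+\ell/2),\qquad\tilde a=\sum_i\omega_r(x-x_i)X_i\quad(y\ge y_0+3\ell/4).$$

Put $\tilde v=\pi(g(x))v$. Then
$$\pi(g)\big(\partial_x+D_{a_{<k}+g\tilde ag^{-1}}\big)v=(\partial_x+D_{\tilde a})\tilde v.$$
Let $\tilde E$ be the energy of $\tilde v$ on $R$, computed with $\tilde a$ in place of $a$. Since $\|v\|_1\le e^{5L_{k+1}}\|v\|$ and $5L_{k+1}<L_{k+2}/2$,
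$$\tilde E\le2E(v;R)+C\int_R\|v\|^2.\tag{11}$$

Let $v_*$ be the mean of $\tilde v$ over the lower third of $R$, where $\tilde a=0$. Poincaré's inequality there, followed by integration along vertical segments, gives
$$\int_R\|\tilde v-v_*\|^2\le C\ell^2\tilde E.\tag{12}$$

Now let $y\ge y_0+3\ell/4$. Take $x$ in the first quarter of $I_i$, and put $x'=x+\frac34|I_i|$. On $I_i$, the function $\tilde a$ is a scalar multiple of $X_i$, and its integral from $x$ to $x'$ is $X_i$. Therefore
$$\|\pi(e^{X_i})\tilde v(x',y)-\tilde v(x,y)\|^2\le|I_i|\int_{I_i}\|(\partial_x+D_{\tilde a})\tilde v\|^2.$$
Integrate in $x$ and $y$, sum over $i$, and use (12). This gives
$$\frac{|R|}m\sum_i\|\pi(e^{X_i})v_*-v_*\|^2\le C\ell^2\tilde E.$$

We also have $|R|\,\|v_*\|^2_{\pm1}\le C\int_R\|v\|^2_{\pm1}$. Apply (3) to $v_*$. The frequency restriction on $v$ and the inequality $bL_k\ge5L_{k+1}+L_k$, together with (12), yield
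$$\int_R\|v\|^2\le C\ell^2\tilde E+Ce^{-2L_k}\int_R\|v\|^2.$$
By (11) and absorption, $\int_R\|v\|^2\le C\ell^2E(v;R)$ for large $k$.

Finally, $|Q|/|R|\le C/\ell$. The scalar Poincaré inequality on $Q$ and (10) give
$$\int_Q\|v\|^2\le C\frac{|Q|}{|R|}\Big(\int_R\|v\|^2+\ell^2E(v;Q)\Big)\le C\ell\,E(v;Q).\qquad∎$$

**Proposition 6.2.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all smooth $\mathcal H^\infty$-valued $v$,*
$$\int_K\|v\|^2\le\varepsilon\Big(E(v;Q_0)+\int_{Q_0}\|v\|^2\Big)+C_\varepsilon\int_{Q_0}\|v\|_{-1}^2.$$

*Proof.* Take a quadratic partition of unity in the variable $\log\log\tau$. It gives real functions $\theta_k(\tau)$, supported where $4L_k\le\log\tau\le5L_{k+1}$, such that $|\theta_k'|\le C/\tau$ and, for each $k_1$,
$$\sum_{k\ge k_1}\theta_k(\tau)^2=1\quad\text{when }\log\tau\ge5L_{k_1}.$$
At most two of the supports overlap at any point. Put $v_k=\theta_k(\Lambda)v$.

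Since $D_a$ is tridiagonal with entries $O(j)$,
$$\sum_k\|[D_a,\theta_k(\Lambda)]v\|^2\le C\|v\|^2.$$
For every $k$, the live squares cover $K$ up to a null set. Lemma 6.1 therefore gives
$$\sum_{k\ge k_1}\int_K\|v_k\|^2\le C4^{-k_1}\sum_{k\ge k_1}E(v_k;Q_0)\le C4^{-k_1}\Big(E(v;Q_0)+\int_{Q_0}\|v\|^2\Big).$$
The remaining frequencies contribute at most $e^{10L_{k_1}}\int_{Q_0}\|v\|_{-1}^2$. Take $k_1$ large. ∎

### 6.5. The operator $N$ is compact

Let $u^j\in C^\infty_{0,1}(\overline\Omega)\cap\operatorname{Dom}\bar\partial^*$ tend weakly to $0$ in $L^2$, with $\|\bar\partial u^j\|+\|\bar\partial^*u^j\|$ bounded. By density of smooth forms in the graph norm and [12, Lemma 1], it suffices to show that $u^j\to0$ in $L^2$.

**Localization.** By interior ellipticity and Kohn's subelliptic estimate at strictly pseudoconvex points, $u^j\to0$ in $L^2$ outside every neighborhood of $\Phi(K\times b\mathbb D)$. After multiplying by a cutoff in $z$, we may assume that the $u^j$ are supported over $|z|<2$.

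**Reduction to a scalar function.** Omit the index $j$, and write $u=u_1\,d\bar z+u_2\,d\bar w$. In the coordinates $(z,w)$, we have $Z=\partial_z+c\,\partial_w$ with $c$ smooth.

By the Morrey–Kohn identity, all antiholomorphic first derivatives of $u_1$ and $u_2$ are bounded in $L^2$. The boundary condition says that $u_2-cu_1$ vanishes on $b\Omega$. Hence $u_2-cu_1$ is bounded in $H^1_0$ and tends to $0$ in $L^2$. The identity
$$-\bar\partial^*u=Zu_1+c_wu_1+\partial_w(u_2-cu_1)$$
shows that $Zu_1$ is also bounded in $L^2$.

Thus, for $v^j=u^j_1\circ\Phi$, the quantities
$$E(v^j;\mathbb C)+\int\big(\|\partial_{\bar\zeta}v^j\|^2+\|v^j\|^2\big)$$
are bounded. It remains to prove that $v^j\to0$ in $L^2$.

**Convergence over $K$.** We know that $v^j\to0$ in $L^2$ on $\{|\zeta|\le1-\eta\}$ for every $\eta>0$. If $T$ is a compact operator defined on $L^2(\mathbb D)$, then $\|T1_{\{|\zeta|>1-\eta\}}\|\to0$ as $\eta\to0$. Hence
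$$\int\|Tv^j\|^2\to0.\tag{13}$$

The projection $\Pi$ preserves $C^\infty(\overline{\mathbb D})$ and commutes with $D_a$. So $E(\Pi v^j;Q_0)\le E(v^j;Q_0)$. Proposition 6.2 and (13), with $T=\Lambda^{-1}\Pi$, give $\int_K\|\Pi v^j\|^2\to0$.

On the disc, $\|(I-\Pi)v\|_{H^1}\le C\|\partial_{\bar\zeta}v\|$. Therefore
$$\|(I-\Pi)v\|^2=\langle(I-\Pi)v,v\rangle\le C\|\partial_{\bar\zeta}v\|\,\|v\|_{(H^1)^*}.$$
The inclusion $L^2\to(H^1)^*$ is compact, so (13) gives $\int\|(I-\Pi)v^j\|^2\to0$.

**Conclusion.** The functions $z\mapsto\|v^j\|$ tend to $0$ in $L^2(K)$, and in $L^2$ on compact subsets of $\mathbb C\setminus K$. They are supported in $|z|<2$, so they tend to $0$ in measure. By (10) they are bounded in $H^1$, hence in $L^4$. They therefore tend to $0$ in $L^2$.

Thus $N$ is compact. Together with §6.3, this proves Theorem C. ∎
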